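# The leading digits of the permanent, and the traveling salesman problem, in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic $2^{o(n)}$-time algorithms for three problems on arbitrary dense inputs.

1. The permanent of a nonnegative $n\times n$ matrix can be computed to any precision of $o(n\log n)$ significant bits. For comparison, the permanent of a 0/1 matrix has fewer than $n\log n$ bits in total. In particular, the perfect matchings of a bipartite graph can be counted exactly whenever there are $(n!)^{o(1)}$ of them.
2. The Hamiltonian cycles of a digraph can be counted within a factor $1+n^{-\omega(1)}$, with arbitrary nonnegative arc weights.
3. The asymmetric traveling salesman problem can be solved exactly for integer costs up to $2^{o(n)}$.

All three rest on an exact algorithm for matrices with $n^{1+o(1)}$ nonzero entries. We prove it directly, without using the recent subexponential algorithms for satisfiability.

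## 1. Introduction

For an $n\times n$ matrix $A$ and a permutation $\pi$ of $[n]$, write $A(\pi)=\prod_i A_{i,\pi(i)}$. A *tour* is a permutation with a single cycle. Put
$$\operatorname{per}A=\sum_{\pi}A(\pi),\qquad \operatorname{ham}A=\sum_{\pi\text{ a tour}}A(\pi).$$
Logarithms are to base 2, and $\ell$ is the bit length of the input. We assume throughout that $n$ exceeds a suitable absolute constant.

### Previous results

**Permanents.** Ryser's formula [Rys] takes $2^n\operatorname{poly}(n)$ operations. Curticapean [Cur] recently lowered the base to $2-10^{-40}$, and certified algebraic branching programs of size $2^{0.999994n}\operatorname{poly}(n)$.

OpenAI [Ope] and Anthropic [Ant] refuted the Exponential Time Hypothesis by solving bounded-degree counting problems of size $m$ in time $2^{O(m/\sqrt{\log m})}$. This covers sparse permanents. With the encoding of [KKN, Lemma 4.5], it reaches average degree $2^{o(\sqrt{\log n})}$. Curticapean observes that the standard reduction gives nothing for dense matrices, and leaves open whether a better one exists.

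For nonnegative matrices, Jerrum, Sinclair and Vigoda [JSV] obtain relative error $\delta$ in randomized time $\operatorname{poly}(\ell,1/\delta)$. In subexponential time this yields $o(n)$ significant bits. In deterministic polynomial time, a subexponential approximation factor is known [KLM].

**Tours.** Bellman [Bel] and Held and Karp [HK] solve the traveling salesman problem (TSP) in $2^n\operatorname{poly}(n)$ steps. For symmetric integer costs up to $W$, Björklund [Bjö] achieves $1.657^n\operatorname{poly}(n,W)$.

Unweighted directed Hamiltonicity was recently decided in subexponential time by Koana, Kumabe and Nederlof [KKN], and also in [DH]. Subexponential algorithms for weighted tours have been recorded for sparse graphs; see [HM] and [KKN, §5.2]. Counting directed Hamiltonian cycles takes time $2^{n-\Omega(\sqrt n)}$ [Li]. To our knowledge, no subexponential algorithm for approximating their number was known.

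### Results

All algorithms below are deterministic. We write $|A|$ for the entrywise absolute value of $A$.

**Theorem 1.** *Let $1/\log n\le\gamma\le 1/2$. Given a rational $n\times n$ matrix $A$, one can compute $\operatorname{per}A$ within additive error $n^{-\gamma n}\operatorname{per}|A|$ in time*
$$2^{O(n\,\gamma^{1/3}\log^2(1/\gamma))}\operatorname{poly}(\ell).$$
*If $A$ has integer entries and $\operatorname{per}|A|\le n^{\gamma n}$, one can compute $\operatorname{per}A$ exactly in this time.*

The exponential factor is $2^{o(n)}$ whenever $\gamma\to0$, however slowly. For nonnegative $A$, the error is relative.

**Theorem 2.** *Given a nonnegative rational $n\times n$ matrix $w$, one can compute a number between $(1-n^{-\log n})\operatorname{ham}w$ and $\operatorname{ham}w$ in time*
$$2^{O\left(n(\log\log n)^{7/3}/(\log n)^{1/3}\right)}\operatorname{poly}(\ell).$$

**Theorem 3.** *The asymmetric TSP on $n$ cities with costs in $\{0,\dots,W\}$ can be solved in time*
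$$2^{O\left(n(\log\log n)^{5/2}/\sqrt{\log n}\right)}\operatorname{poly}(W).$$

No triangle inequality is assumed. The common ingredient is the following exact algorithm.

**Theorem 4.** *Let $f\in\{\operatorname{per},\operatorname{ham}\}$ and $10\sqrt{\log\log n/\log n}\le\varepsilon\le1/2$. Let $S$ and $E$ be $n\times n$ matrices over $\mathbb Q(\mathrm i)$, where $S$ has at most $n^{1+\varepsilon^2/40}$ nonzero entries and $E$ is arbitrary. The coefficients of $z^j$ in $f(S+zE)$, for all $j\le\varepsilon n$, can be computed in time $2^{O(n\varepsilon\log^2(1/\varepsilon))}\operatorname{poly}(\ell)$.*

Taking $E=0$ gives exact subexponential algorithms for average degree $n^{o(1)}$.

**What is not proved.** We do not obtain a $2^{o(n)}$ algorithm for the exact permanent of every matrix, so Theorem 1 does not supersede the theorem of [Cur] over arbitrary rings. Theorem 3 is subexponential only when $\log W=o(n)$.

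### Methods and credit

The idea of writing a sum as a signed combination of terms, each cheap along its own cut, comes from [Ope, Ant]; see the accounts in [Maj, ALPPW]. We claim no priority for that mechanism. Here it takes the form of a statement about matrices: every sparse matrix is a low-rank matrix plus a matrix that only makes short hops in a hypercube. The proof uses the polynomial method for non-rigidity, in the spirit of Alman and Williams [AW]. The low-rank part is handled as in Barvinok's algorithm [Bar].

For Theorem 1 we expand the permanent in a Taylor series around a spectral sparsifier of the input. Theorem 4 computes the first $\varepsilon n$ terms, and the remaining terms are superexponentially small.

The sparsification behind Theorem 3 is essentially the container argument of [KKN], with cost order in place of lexicographic order. Like theirs, it uses the rank-based approach of [BCKN]. That argument preserves one solution. For Theorem 2 we prove a weighted version, Lemma 9, which preserves almost all of the total weight.

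## 2. Sparse matrices

In this section $\mathbb K=\mathbb Q(\mathrm i)$ and $f\in\{\operatorname{per},\operatorname{ham}\}$. Note that $f$ is linear in each row.

### 2.1 Block diagonal plus low rank

We use MacMahon's master theorem. For a square matrix $M$,
$$\frac1{\det(I-M)}=\sum_{\alpha}\,[v^\alpha]\prod_a (Mv)_a^{\alpha_a}\tag{1}$$
as formal power series in the entries of $M$. Here $\alpha$ ranges over nonnegative integer vectors, and brackets extract coefficients.

**Lemma 5.** *Let $A=B+UV$ be given, where $B$ is block diagonal for a partition of $[n]$ into blocks of size at most $b$, and $U,V$ have sizes $n\times r$ and $r\times n$ with $r\le n$. Then $f(A)$ can be computed in time polynomial in $2^{b+r}\binom{2n+2r}{2r}\,\ell$.*

*Proof.* Work over $\mathbb K[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$, and let $X=\operatorname{diag}(x_1,\dots,x_n)$. Put $X'=0$ if $f=\operatorname{per}$, and $X'=\operatorname{diag}(0,x_2,\dots,x_n)$ if $f=\operatorname{ham}$. Then
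$$f(A)=[x_1\cdots x_n]\,\frac{\det(I-X'A)}{\det(I-XA)}.\tag{2}$$
For the permanent this follows from (1). For $\operatorname{ham}$, Cramer's rule identifies the quotient with $((I-XA)^{-1})_{11}$, the generating function of closed walks at vertex 1.

For each block $\beta$, let $X_\beta,B_\beta,U_\beta,V_\beta$ be the corresponding submatrices, and set
$$\delta_\beta=\det(I-X_\beta B_\beta),\qquad M_\beta=V_\beta(I-X_\beta B_\beta)^{-1}X_\beta U_\beta .$$
These involve only the variables $x_i$ with $i\in\beta$. Define $\delta'_\beta,M'_\beta$ likewise from $X'$. The identity $\det(I-PQ)=\det(I-QP)$ gives
$$\det(I-XA)=\Big(\prod_\beta\delta_\beta\Big)\det\Big(I_r-\sum_\beta M_\beta\Big),\tag{3}$$
and the same holds with primes.

We now express the $r\times r$ determinants as linear functionals of products over blocks. Let $\mathcal B$ be $\mathbb K[u_1,\dots,u_r,v_1,\dots,v_r]$ modulo the monomials of degree above $2n$. Let $\Phi_1$ be the linear functional that sends $u^\alpha v^\alpha$ to $\prod_a\alpha_a!$ and all other monomials to zero. If the entries of $M$ lie in the ideal $(x_1,\dots,x_n)$, then any product of $n+1$ of them vanishes, and (1) gives
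$$\Phi_1\big(\exp(u^{\mathsf T}Mv)\big)=1/\det(I-M).$$

Let $\mathcal F$ be the even part of the exterior algebra on $\xi_1,\theta_1,\dots,\xi_r,\theta_r$. It is commutative. The coefficient of $\xi_1\theta_1\cdots\xi_r\theta_r$ in $\exp(\xi^{\mathsf T}Q\theta)=\prod_a(1+\xi_a(Q\theta)_a)$ is $\det Q$. Let $\Phi_2(g)$ be the coefficient of that monomial in $g\exp(\xi^{\mathsf T}\theta)$. Then
$$\Phi_2\big(\exp(-\xi^{\mathsf T}M'\theta)\big)=\det(I-M').$$

Different blocks use disjoint sets of variables $x_i$. So (2) and (3) give
$$f(A)=(\Phi_1\otimes\Phi_2)\Big(\prod_\beta G_\beta\Big),\qquad 
G_\beta=\Big[\prod_{i\in\beta}x_i\Big]\ \frac{\delta'_\beta}{\delta_\beta}\exp\big(u^{\mathsf T}M_\beta v-\xi^{\mathsf T}M'_\beta\theta\big).$$

Each $G_\beta$ lies in $\mathcal B\otimes\mathcal F$, which has dimension at most $4^r\binom{2n+2r}{2r}$. It is computed by polynomially many operations in an algebra at most $2^b$ times larger. For this we use division-free determinants and the finite series for inverses and exponentials. Up to factorial denominators, every number that occurs is an integer polynomial in the entries of $B,U,V$, of polynomial degree and coefficient length. It therefore has polynomial bit length. ∎

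### 2.2 Short hops plus low rank

Let $d=\lfloor\frac1{10}\log n\rfloor$ and $K=2^d$. We give $\mathbb F_2^d$ the Hamming distance.

**Lemma 6.** *Let $\varepsilon$ and $S$ be as in Theorem 4. In polynomial time one can find a labeling $p:[n]\to\mathbb F_2^d$ and a matrix $N$ such that:*

1. *every label is used at most $2n/K$ times;*
2. *$N_{ij}=0$ whenever $p(i)$ and $p(j)$ are at distance more than $\varepsilon d$;*
3. *$S-N$ has rank at most $3\varepsilon n$.*

*Proof.* Put $D=n^{\varepsilon^2/40}$. The lower bound on $\varepsilon$ gives $D\ge(\log n)^{5/2}\ge8/\varepsilon$.

At most $\varepsilon n$ rows and $\varepsilon n$ columns have more than $D/\varepsilon$ nonzero entries. Remove their entries, which costs rank at most $2\varepsilon n$. Put the remaining diagonal entries into $N$. Let $\mathcal E$ be the set of nonzero positions that are left. Then $|\mathcal E|\le nD$, and each position in $\mathcal E$ shares an index with at most $4D/\varepsilon$ positions in $\mathcal E$.

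*The labeling.* Choose the labels uniformly and 4-wise independently. For $u,v\in\mathbb F_2^d$, let $\mathcal E_{uv}$ be the set of $(i,j)\in\mathcal E$ with $p(i)=u$ and $p(j)=v$. Its size has mean at most $nD/K^2$ and variance at most $4nD^2/\varepsilon$. Chebyshev's inequality gives
$$\Pr\big[\,|\mathcal E_{uv}|>2nD/K^2\,\big]\le \frac{4K^4}{\varepsilon n},\qquad 
\Pr\big[\,|p^{-1}(u)|>2n/K\,\big]\le \frac Kn .$$
Since $K\le n^{1/10}$, these probabilities sum to $o(1)$ over all $u,v$. Searching a standard 4-wise independent family of size $O(n^4)$ finds a labeling for which none of these events occurs.

*Translations.* For $g\in\mathbb F_2^d$, let $T_g$ be the $K\times K$ permutation matrix with ones at the positions $(u,u+g)$. Let $Y=\sum_{a:\,g_a=1}T_{e_a}$, where $e_a$ is the $a$th unit vector.

The characters $u\mapsto(-1)^{\chi\cdot u}$ diagonalize both matrices. If the supports of $\chi$ and $g$ share $j$ coordinates, then $T_g$ has eigenvalue $(-1)^j$ and $Y$ has eigenvalue $|g|-2j$. At most $\lfloor\varepsilon d\rfloor+1$ integers $j$ satisfy $\big||g|-2j\big|\le\varepsilon d$. By interpolation, there is a rational polynomial $\phi$ of degree at most $\varepsilon d$ with $\phi(|g|-2j)=(-1)^j$ for all of them.

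Set $N_g=\phi(Y)$. Its $(u,v)$ entry vanishes when $u$ and $v$ are at distance more than $\varepsilon d$. For uniformly random $\chi$, the eigenvalue of $Y$ is a sum of at most $d$ independent signs. Hoeffding's inequality therefore gives
$$\operatorname{rank}(T_g-N_g)\le 2Ke^{-\varepsilon^2d/2}\le 4Kn^{-\varepsilon^2/20}=4K/D^2.\tag{4}$$

*Layers.* For each $g$ and each positive integer $s\le 2nD/K^2$, form a *layer* by taking the $s$th position $(i_u,j_u)$ of $\mathcal E_{u,u+g}$, for every $u$ for which it exists. There are at most $2nD/K$ layers, and they partition $\mathcal E$.

The restriction of $S$ to a layer equals $PT_gQ$. Here column $u$ of $P$ is $S_{i_uj_u}e_{i_u}$, row $u+g$ of $Q$ is $e_{j_u}^{\mathsf T}$, and both are zero if the position does not exist.

Column $u$ of $P$ and row $u$ of $Q$ are supported on $p^{-1}(u)$. Hence $PN_gQ$ satisfies condition 2. Add $PN_gQ$ to $N$ for every layer. By (4), the total error has rank at most $(2nD/K)(4K/D^2)=8n/D\le\varepsilon n$. ∎

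### 2.3 Proof of Theorem 4

Write $S=N+UV$ by Lemma 6, where $U$ has at most $3\varepsilon n$ columns. Introduce variables $t_1,\dots,t_d$, and set
$$N(t)_{ij}=N_{ij}\prod_{a:\ p(i)_a\ne p(j)_a}t_a,\qquad A(t,z)=N(t)+UV+zE .$$
Setting every $t_a=1$ recovers $S+zE$.

The polynomial $f(A(t,z))$ has degree at most $n$ in each variable, and total degree at most $\varepsilon dn$ in $t$. It has $n^{O(\log n)}$ monomials. It therefore suffices to compute the coefficient of one monomial $t^cz^j$, where $\sum_a c_a\le\varepsilon dn$ and $j\le\varepsilon n$.

Let $h=\lceil\log(1/\varepsilon)\rceil\le d$, and let $J$ consist of the $h$ indices with the smallest $c_a$. Then
$$j+\sum_{a\in J}c_a\le(h+1)\varepsilon n.\tag{5}$$
Partition $[n]$ into blocks according to the coordinates of $p(i)$ in $J$. Each block has size at most $2n/2^h\le2\varepsilon n$.

Let $B$ be the part of $N(t)$ inside the diagonal blocks, and let $C=N(t)-B+zE$. Every entry of $C$ lies in the ideal $\mathfrak a$ generated by $z$ and the $t_a$ with $a\in J$.

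For $I\subseteq[n]$, let $A_I$ take its rows in $I$ from $C$, and its other rows from $B+UV$. Linearity in the rows gives
$$f(A(t,z))=\sum_I f(A_I),\qquad f(A_I)\in\mathfrak a^{|I|}.$$
By (5), only sets with $|I|\le(h+1)\varepsilon n$ contribute to our coefficient.

For such $I$, the matrix $A_I$ is block diagonal plus a matrix of rank at most $(h+4)\varepsilon n$. We evaluate $f(A_I)$ at every point $(t,z)\in\{0,\dots,n\}^{d+1}$ by Lemma 5, and interpolate.

The bound $\binom{n+r}{r}\le(e(n+r)/r)^r$ shows that both the number of sets $I$ and the exponential factor in Lemma 5 are $2^{O(nh\varepsilon\log(1/\varepsilon))}$. This is the claimed running time. ∎

## 3. Dense matrices

Write $\|\cdot\|$ for the operator norm. We use the following theorem of Batson, Spielman and Srivastava [BSS].

> Given a nonnegatively weighted graph on $k$ vertices with Laplacian $\mathcal L$, and $0<\eta<1$, one can find in deterministic polynomial time a reweighted subgraph with $O(k/\eta^2)$ edges whose Laplacian lies between $(1-\eta)\mathcal L$ and $(1+\eta)\mathcal L$.

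**Proposition 7.** *Let $f\in\{\operatorname{per},\operatorname{ham}\}$ and $1/\log n\le\gamma\le1/2$. Let $B$ be a matrix over $\mathbb Q(\mathrm i)$ such that all row and column sums of $|B|$ are at most 2. Then $f(B)$ can be computed within additive error $n^{-7\gamma n}$ in time $2^{O(n\gamma^{1/3}\log^2(1/\gamma))}\operatorname{poly}(\ell)$.*

*Proof.* Put $\varepsilon=10\gamma^{1/3}$. If $\varepsilon>1/2$, the classical exact algorithms meet the time bound. Otherwise $\varepsilon$ is in the range of Theorem 4. Put $\eta=n^{-\varepsilon^2/100}$, which tends to zero.

*A norm bound.* Every complex $n\times n$ matrix $M$ satisfies
$$|f(M)|\le\|M\|^n.\tag{6}$$
For the permanent this is due to Gurvits [Gur]. To prove it, let $x$ be uniform in $\{\pm1\}^n$. If $P$ is homogeneous of degree $n$, then $\mathbb E[x_1\cdots x_nP(x)]$ is its coefficient of $x_1\cdots x_n$.

For $f=\operatorname{per}$, take $P=\prod_i(Mx)_i$. The AM–GM inequality gives $|P(x)|\le(\|Mx\|^2/n)^{n/2}\le\|M\|^n$. For $f=\operatorname{ham}$, take $P=((\operatorname{diag}(x)M)^n)_{11}$, which obeys the same bound.

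*Sparsification.* Write $B=\sum_{k=0}^3\mathrm i^kB_k$ with $0\le B_k\le|B|$ entrywise. The bipartite graph with weights $B_k$ has weighted degrees at most 2. Its Laplacian therefore has norm at most 4, and it has $-B_k$ as an off-diagonal block.

Apply [BSS] with parameter $\eta/32$ to each of the four graphs, and combine the resulting blocks. Rounding the entries to $O(\log n)$ bits gives a matrix $S$ over $\mathbb Q(\mathrm i)$ with $\|B-S\|\le\eta$. Its number of nonzero entries is $O(n^{1+\varepsilon^2/50})\le n^{1+\varepsilon^2/40}$.

*Taylor expansion.* Put $E=B-S$ and $f(S+zE)=\sum_jc_jz^j$. On the circle $|z|=1/\eta$ we have $\|S+zE\|\le4$, because $\|B\|\le2$. By (6) and Cauchy's estimate, $|c_j|\le4^n\eta^j$. Hence
$$\Big|f(B)-\sum_{j\le\varepsilon n}c_j\Big|\le2\cdot4^n\eta^{\varepsilon n}=2\cdot4^n\,n^{-10\gamma n}\le n^{-7\gamma n},$$
where the last step uses $n^\gamma\ge2$. Theorem 4 computes the truncated sum. ∎

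### Proof of Theorem 1

A bipartite matching test decides whether $\operatorname{per}|A|=0$, in which case we output zero.

Otherwise we use matrix scaling [LSW]. In polynomial time it finds positive rational diagonal matrices $X,Y$ such that $P=X|A|Y$ has row sums 1 and column sums within $1/(2n)$ of 1.

We check that $\operatorname{per}P\ge6^{-n}$. Repeatedly subtract positive multiples of permutation matrices from $P$, keeping it nonnegative. Suppose the common row sum is currently $\tau>1/2$. The column sums are at most $\tau+1/(2n)$. Any $k$ rows therefore meet at least $k\tau/(\tau+1/(2n))>k-1$ columns. By Hall's theorem we can subtract again, until an entry vanishes or $\tau$ reaches $1/2$.

Thus $P\ge Q/2$ entrywise for some doubly stochastic $Q$. The Egorychev–Falikman theorem [Ego, Fal] gives $\operatorname{per}Q\ge n!/n^n\ge e^{-n}$, and so $\operatorname{per}P\ge6^{-n}$.

Apply Proposition 7 to $XAY$. The error is at most
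$$n^{-7\gamma n}\le 8^{-n}n^{-4\gamma n}\le n^{-4\gamma n}\operatorname{per}P .$$
Dividing by $\det X\det Y$ gives $\operatorname{per}A$ within $n^{-4\gamma n}\operatorname{per}|A|$. If $\operatorname{per}|A|\le n^{\gamma n}$, this error is below $1/2$, so for an integer matrix rounding gives the exact value. ∎

## 4. Fingerprints of tours

The matrix-scaling lower bound has no analogue for tours, since a doubly stochastic matrix can have $\operatorname{ham}=0$. We replace it by showing that a few arcs of a tour predict the others. Fix
$$m=\lfloor n/\log^6n\rfloor,\qquad \Lambda=\lceil4en/m\rceil=O(\log^6n).$$
Then $4^m\binom nm\le\Lambda^m$. Also $n^{O(m)}=2^{O(n/\log^5n)}$, so we can afford exhaustive search over sets of $m$ arcs.

### 4.1 Pieces and exchanges

A *piece* on a set $R\subset[n]$ of size $m$ is an injection $T:R\to[n]$. We identify it with its set of arcs $(i,T(i))$. For an injection $\sigma:R\to[n]$, define the *exchange class*
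$$\mathcal C_\sigma=\{T:\ T(R)=\sigma(R),\ \text{and }\sigma^{-1}T\text{ is a single cycle on }R\}.$$

Delete from a tour $\pi$ the arcs whose tails lie in $R$. This leaves $m$ disjoint paths, possibly single vertices, that end at the vertices of $R$. Let $\sigma(i)$ be the first vertex of the path ending at $i$. Then $\mathcal C_\sigma$ is exactly the set of pieces that complete these paths to a tour. In particular, it contains $\pi|_R$.

**Lemma 8.** *Fix $R$, a set $\mathcal T$ of pieces on $R$, and a total order on $\mathcal T$. At most $\Lambda^m$ pieces are the first element of $\mathcal T\cap\mathcal C_\sigma$ for some $\sigma$.*

*Proof.* Fix $i_0\in R$, and write $\mathbf 1[\cdot]$ for an indicator. Consider
$$\sum_{X,Y,Z}\mathbf 1[T(X)=Y,\ T(R)=Z]\cdot\mathbf 1[\sigma(X)=Y,\ \sigma(R)=Z],$$
where $i_0\in X\subseteq R$, $Y\subseteq Z\subseteq[n]$ and $|Z|=m$.

The sum is zero unless $T(R)=\sigma(R)$. In that case it counts the $\sigma^{-1}T$-invariant sets containing $i_0$. There are $2^{c-1}$ of them, where $c$ is the number of cycles of $\sigma^{-1}T$. Modulo 2, the sum therefore equals $\mathbf 1[T\in\mathcal C_\sigma]$. So the matrix with these entries has rank at most $4^m\binom nm\le\Lambda^m$ over $\mathbb F_2$.

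Now let $T_1<\dots<T_k$, with $T_j$ first in $\mathcal T\cap\mathcal C_{\sigma_j}$. Then $T_i\notin\mathcal C_{\sigma_j}$ for $i<j$. This gives a triangular $k\times k$ submatrix with unit diagonal, so $k\le\Lambda^m$. ∎

### 4.2 Predictions

A *score* is a function $\lambda$ from pieces to $[0,1]$, not identically zero, whose sum over the pieces on each fixed $R$ is at most $\Lambda^m$.

Given a score, draw a piece with probability proportional to $\lambda$ and list its arcs in uniformly random order. A *fingerprint* is a sequence $F$ of fewer than $m$ arcs. If $F$ is a possible beginning of the random list, define the matrix $q_F$ by
$$q_F(e)=\begin{cases}1&\text{if $e$ occurs in }F,\\ n\cdot\Pr[\text{the next arc is }e\mid\text{the list begins with }F]&\text{otherwise.}\end{cases}$$
For all other $F$, put $q_F=0$. In either case,
$$\sum_e q_F(e)\le2n.\tag{7}$$

The total score is at most $\binom nm\Lambda^m$. So if $e_1,\dots,e_m$ lists a piece $T$ of positive score, that list has probability at least $\lambda(T)/(n\Lambda)^m$. The chain rule gives
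$$\prod_{k=0}^{m-1}q_{(e_1,\dots,e_k)}(e_{k+1})\ \ge\ \lambda(T)\,\Lambda^{-m}.\tag{8}$$

### 4.3 Proof of Theorem 3

Let $c_{ij}$ be the costs. For tie-breaking only, add $2^{-((i-1)n+j)}$ to the cost of arc $(i,j)$. These perturbations sum to less than 1, and distinct sets of arcs now have distinct costs. The unique optimal tour $\pi$ is therefore also optimal for $c$.

Set $\lambda(T)=1$ if $T$ is the cheapest member of some exchange class, and $\lambda(T)=0$ otherwise. By Lemma 8 this is a score. Every piece of $\pi$ has score 1, since otherwise an exchange would improve $\pi$.

Choose arcs $e_1,\dots,e_m$ of $\pi$ in turn, letting $e_{k+1}$ minimize $q_{(e_1,\dots,e_k)}$ among the arcs of $\pi$ not yet chosen. Some factor in (8) is at least $1/\Lambda$. For the corresponding fingerprint $F$, the whole of $\pi$ lies in
$$\mathcal E_F=\{e:\ q_F(e)\ge1/\Lambda\}.$$
By (7), every set $\mathcal E_F$ has at most $2\Lambda n\le n\log^{10}n$ arcs.

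The algorithm computes all sets $\mathcal E_F$ by exhaustive search. For each one, let $S_{ij}=(n!+1)^{c_{ij}}$ on $\mathcal E_F$ and $S_{ij}=0$ elsewhere. Compute $\operatorname{ham}S$ by Theorem 4 with $\varepsilon=20\sqrt{\log\log n/\log n}$, for which $n^{\varepsilon^2/40}=\log^{10}n$.

The digits of $\operatorname{ham}S$ in base $n!+1$ count the tours in $\mathcal E_F$ of each cost. The least cost found over all $F$ is the optimum. An optimal tour is recovered by deleting arcs of a best $\mathcal E_F$ one at a time, whenever the optimum survives. The entries of $S$ have $O(Wn\log n)$ bits, which gives the stated time. ∎

## 5. Counting tours

Let $w$ be a nonnegative matrix and $Z=\operatorname{ham}w$. Let $w(T)$ be the product of the weights of the arcs of a piece $T$. Put $\lambda(T)=0$ if $w(T)=0$, and otherwise
$$\lambda(T)=\max_{\sigma:\ T\in\mathcal C_\sigma}\ \frac{w(T)}{\sum_{T'\in\mathcal C_\sigma}w(T')}.\tag{9}$$
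If $\lambda$ vanishes identically, then $Z=0$ and we are done.

Otherwise $\lambda$ is a score. To see this, order the positive-weight pieces on $R$ by independent exponential clocks with rates $w(T)$. The quotient in (9) is the probability that $T$ comes first in $\mathcal C_\sigma$. So $\sum_T\lambda(T)$ is at most the expected number of pieces that come first in some class. By Lemma 8, this is at most $\Lambda^m$.

Define the matrices $q_F$ from this score. A *probe* is a random sequence of distinct vertices, drawn as follows. Choose its length $k\in\{0,\dots,m-1\}$ with probability proportional to $1/(n-k)$, and then choose the sequence uniformly. A probe reads from a tour the fingerprint formed by the arcs leaving those vertices. The distribution of the probe does not depend on the tour.

**Lemma 9.** *Suppose $Z>0$, and put $\mu(\pi)=w(\pi)/Z$. Let $\pi$ be a tour with $\mu(\pi)\ge n^{-2n}$. With probability at least $1/(4\log n)$, a probe reads from $\pi$ a fingerprint $F$ with*
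$$q_F(\pi)\ge(4\Lambda)^{-n}\mu(\pi).$$

*Proof.* Draw a tour $\Pi$ from $\mu$. Condition on all its arcs with tails outside a set $R$ of size $m$. Then $\Pi|_R$ is distributed on an exchange class in proportion to $w$. So the conditional probability that $\Pi|_R=\pi|_R$ is at most $\lambda(\pi|_R)$. By averaging, the same bound holds if we condition on only some of the arcs outside $R$.

Let $J=\lfloor n/m\rfloor$. For any disjoint sets $R_1,\dots,R_J$ of size $m$, it follows that
$$\mu(\pi)\le\prod_{j=1}^J\lambda(\pi|_{R_j}).$$
Put $\beta=\mathbb E_R\log\lambda(\pi|_R)\le0$, where $R$ is a uniform $m$-set. Taking logarithms and averaging over the $R_j$ gives $\log\mu(\pi)\le J\beta$. Since $n/(mJ)\le1+2m/n$ and $\log\mu(\pi)\ge-2n\log n$, we get
$$\frac nm\,\beta\ \ge\ \log\mu(\pi)-4m\log n\ \ge\ \log\mu(\pi)-n.\tag{10}$$

Next let $e_1,\dots,e_m$ be a uniform sequence of distinct arcs of $\pi$, and let $F_k=(e_1,\dots,e_k)$. Since $q_{F_k}$ equals 1 on the arcs of $F_k$,
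$$\mathbb E\big[\log q_{F_k}(e_{k+1})\mid F_k\big]=\frac{\log q_{F_k}(\pi)}{n-k}.$$
Put $\kappa=\sum_{k<m}1/(n-k)\ge m/n$. Taking expected logarithms in (8) shows that the fingerprint $F$ read by a probe satisfies
$$\kappa\,\mathbb E\log q_F(\pi)\ge\beta-m\log\Lambda .$$
The right side is negative, so (10) gives
$$\mathbb E\log q_F(\pi)\ \ge\ \frac nm\,\beta-n\log\Lambda\ \ge\ \log\mu(\pi)-n-n\log\Lambda .$$

By (7) and AM–GM, $q_F(\pi)\le2^n$. Thus $Y=n-\log q_F(\pi)$ is nonnegative, and its mean is at most
$$y=2n+n\log\Lambda-\log\mu(\pi).$$
By Markov's inequality, $Y<y+n$ with probability at least $n/(y+n)\ge1/(4\log n)$. On this event $q_F(\pi)>2^{-y}=(4\Lambda)^{-n}\mu(\pi)$. ∎

### Proof of Theorem 2

Put $s=\lceil4\log^3n\rceil$ and $C=36s\Lambda=O(\log^9n)$.

**Step 1: branching.** Let $\mathbf p$ be a tuple of $s$ independent probes. Let $\varphi$ assign a successor to each vertex occurring in $\mathbf p$. For fixed $\mathbf p$, there are at most $n^{sm}\le2^n$ choices of $\varphi$, and every tour agrees with exactly one of them. There are $2^{O(n/\log^2n)}$ pairs $(\mathbf p,\varphi)$ in total, and the algorithm enumerates all of them.

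Each pair determines fingerprints $F^1,\dots,F^s$. Let $q=\frac1s\sum_kq_{F^k}$, with row sums $r_i$ and column sums $c_j$. Define
$$\hat q_{ij}=\frac{q_{ij}}{(1+r_i)(1+c_j)}.$$
All row and column sums of $\hat q$ are at most 1. By (7) and AM–GM, the products $\prod_i(1+r_i)$ and $\prod_j(1+c_j)$ are each at most $3^n$. Hence every tour $\pi$ satisfies
$$\hat q(\pi)\ge(9s)^{-n}\max_kq_{F^k}(\pi).$$

Suppose $Z>0$. Call a tour $\pi$ of positive weight *good for $\mathbf p$* if $\hat q(\pi)\ge C^{-n}\mu(\pi)$ in the branch $\varphi$ that agrees with $\pi$. By Lemma 9, a tour with $\mu(\pi)\ge n^{-2n}$ fails to be good with probability at most $e^{-\log^2n}$. The other tours have total $\mu$-mass at most $n^{-n}$. Therefore
$$\mathbb E_{\mathbf p}\sum_{\pi\text{ good for }\mathbf p}w(\pi)\ \ge\ \big(1-e^{-\log^2n}-n^{-n}\big)Z.\tag{11}$$

**Step 2: truncation.** In a branch $(\mathbf p,\varphi)$, keep an arc $(i,j)$ if $w_{ij}>0$ and $\hat q_{ij}>0$, and if either $i$ is unprobed or $j=\varphi(i)$. For kept arcs, set
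$$a_{ij}=\big\lceil\log(w_{ij}/\hat q_{ij})\big\rceil,\qquad b_{ij}=2^{-a_{ij}}w_{ij}\le\hat q_{ij}.$$
For the other arcs, set $a_{ij}=b_{ij}=0$. Define the Laurent polynomial
$$h(\zeta)=\operatorname{ham}\big((b_{ij}\zeta^{a_{ij}})_{i,j}\big)=\sum_k h_k\zeta^k .$$
Then $2^kh_k$ is the total $w$-weight of the tours on kept arcs with $\sum_ia_{i,\pi(i)}=k$.

For an integer $t$, put
$$Z_t=\mathbb E_{\mathbf p}\sum_\varphi\sum_{k\le t}2^kh_k .$$
For each $\mathbf p$, every tour is counted at most once, so $Z_t\le Z$.

Suppose again that $Z>0$. A good tour uses only kept arcs in its own branch, and it satisfies
$$2^{\sum_ia_{i,\pi(i)}}\le 2^n\,w(\pi)/\hat q(\pi)\le(2C)^nZ .$$
So for $t^*=\lceil\log((2C)^nZ)\rceil$, the number $Z_{t^*}$ is at least the right side of (11).

**Step 3: evaluation.** The values of $\lambda$, $q_F$, $\hat q$ and $b$ are computed exactly by exhaustive search. They have $n^{O(m)}\operatorname{poly}(\ell)$ bits. Hence the exponents of $h$ lie in a known interval $[-H,H]$ with $H\le n^{O(m)}\operatorname{poly}(\ell)$. Fourier inversion gives
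$$h_k=\frac1{2H+1}\sum_{\zeta^{2H+1}=1}\zeta^{-k}h(\zeta)\qquad(|k|\le H).$$

When $|\zeta|=1$, the matrix defining $h(\zeta)$ has absolute row and column sums at most 1. Put $\eta=(8C)^{-n}$, and apply Proposition 7 with $\gamma=\log(8C)/\log n$. Its error is at most $\eta^7$.

The powers of $\zeta$ may be rounded to elements of $\mathbb Q(\mathrm i)$ with polynomially many bits. Indeed, changing entries of modulus at most 1 by at most $\delta$, within the unit disc, changes $\operatorname{ham}$ by at most $n^{n+1}\delta$. We thus obtain every $h_k$ within $\eta$.

Summing over $k$ and $\varphi$ and averaging over $\mathbf p$ gives a real estimate $\tilde Z_t$ with
$$|\tilde Z_t-Z_t|\le\delta_t:=2^{t+n+1}\eta .$$

**Step 4: output.** If $Z>0$, then $|t^*|$ is at most a fixed polynomial in $\ell$. Output the maximum of zero and the numbers $\tilde Z_t-\delta_t$, over all $t$ in that range.

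The output never exceeds $Z$, which settles the case $Z=0$. If $Z>0$, then $\delta_{t^*}\le2^{2-n}Z$, and the output is at least
$$Z_{t^*}-2\delta_{t^*}\ \ge\ \big(1-e^{-\log^2n}-n^{-n}-2^{3-n}\big)Z\ \ge\ (1-n^{-\log n})Z .$$

Finally, $\gamma=\Theta(\log\log n/\log n)$. Each call to Proposition 7 therefore takes the time stated in Theorem 2. There are $2^{O(n/\log^2n)}\operatorname{poly}(\ell)$ calls, and this factor is absorbed in that bound. ∎
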